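\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{op}{Open Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\inte}{int}

\title[Differentiability of the limit shape]{Differentiability of the Limit Shape for the orthant model and oriented percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For large enough $p$, the cluster of $0$ in the orthant model on $\Z^d$ is asymptotic to a deterministic convex cone. We prove that the boundary of this cone is continuously differentiable away from its apex. This holds in every dimension, and for all $p<1$ above the critical value at which the cluster becomes confined to a cone. The same proof shows that the limit shape of supercritical oriented percolation is differentiable, in every dimension, in all directions in which the cluster spreads at less than the maximal speed.
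\end{abstract}

\maketitle

\section{Introduction and Main Result}
Let $d\geq 2$, let $\mathcal{E}_+:=\{e_1,\dots,e_d\}$ and $\mathcal{E}_-:=-\mathcal{E}_+$, and write $\one:=e_1+\dots+e_d$. In the orthant model of Holmes and Salisbury \cite{HS14}, the vertices of $\Z^d$ choose their outgoing edges independently: these point in the directions $\mathcal{E}_+$ with probability $p$, and in the directions $\mathcal{E}_-$ otherwise. Let $\mathcal{C}_0$ be the set of vertices that can be reached from $0$, and let $\mathcal{C}_0^*:=\mathcal{C}_0+e_1\mathbb{N}_0$ be the filled cluster. With $\mathcal{K}_\eta:=\{x:x\cdot\one\geq\eta\|x\|_1\}$, we set
\[
\tilde p_c:=\inf\big\{p\::\:\exists\eta>0\text{ s.t. }\PP_p(\mathcal{C}_0\subset-n\one+\mathcal{K}_\eta\text{ for some }n)=1\big\}.
\]

Holmes and Salisbury \cite{HSshape} proved a shape theorem for large $p$, and Beekenkamp \cite[Thm.~1, Cor.~1]{B} extended it to all $p>\tilde p_c$ by means of a sharp threshold result. It states that there is a deterministic closed convex cone $C$, with $[0,\infty)^d\subset C\subset\mathcal{K}_\eta$ for some $\eta>0$, such that almost surely
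\begin{equation}\label{eq:shape}
\tfrac1n\mathcal{C}_0^*\to C\quad\text{locally in the Hausdorff sense.}
\end{equation}
The cone is described by the shape function $\gamma(x)=\inf\{s:x+s\one\in C\}$. At $p=1$ its cross-section is a simplex. Simulations in \cite{HSshape} for $d=3$ show this triangle becoming rounded as $p$ decreases. We prove that any amount of randomness removes all corners and ridges.

\begin{thm}\label{thm:main}
Consider the orthant model on $\Z^d$ with $\tilde p_c<p<1$. Then $C$ has a unique supporting hyperplane at every boundary point other than $0$. Equivalently, $\gamma$ is continuously differentiable on $\R^d\setminus\R\one$.
\end{thm}

The proof also applies to oriented percolation on $\Z^{d-1}\times\Z$, where the edges from $(x,n)$ to $(y,n+1)$ with $\|x-y\|_1\leq1$ are open independently with probability $p$. In the supercritical phase, the cluster of $0$, if infinite, is asymptotic to the cone $C=\{(x,s):\mu_p(x)\leq s\}$ for a norm $\mu_p\geq\|\cdot\|_1$, see \cite{GGM}. The unit ball of $\mu_p$ is the limit shape.

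\begin{thm}\label{thm:op}
Consider supercritical oriented percolation on $\Z^{d-1}\times\Z$. Then $\mu_p$ is differentiable at every $x$ with $\mu_p(x)>\|x\|_1$.
\end{thm}

The condition on $x$ cannot be dropped. If $d\geq4$ and $p$ is close to $1$, then $\mu_p(e_1+e_2)=2$, by the flat edge mechanism of Durrett and Liggett \cite{DL}. At this point $\mu_p$ inherits the ridge of $\|\cdot\|_1$.

Differentiability of limit shapes is an old problem for lattice growth models, see \cite{ADH}. Auffinger and Damron \cite{AD} proved it at the endpoints of the flat edge in planar first-passage percolation, and Bakhtin and Dow \cite{BD} proved it for a class of continuum models. Recently it was established for planar first-passage percolation with Gamma weights \cite{OAI}, and Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted that argument to the planar corner growth model. These lattice results concern two-dimensional shapes, which corresponds to $d=3$ here. We do not use them, and we know of no earlier differentiability result in the literature for the two models above when $d\geq3$.

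\begin{cor}
Let $d\geq3$ and $\tilde p_c<p<1$. The cone of the orthant model has uncountably many extreme rays. In particular, it is not polyhedral.
\end{cor}

Indeed, $C$ has uncountably many supporting hyperplanes. Each contains an extreme ray, and by Theorem \ref{thm:main} no two contain the same one.

The main step of the proof is an exchange inequality between probability and displacement. Roughly, suppose that $0$ reaches $z$ with probability $e^{-n}$, and that $w$ is a vector in the interior of $C$ such that each shift of the target by $-w$ costs a large factor in probability. Then $0$ reaches $z+Anw$ with probability bounded below, where $A$ does not depend on the direction of $w$. At a corner of $C$, the vector $w$ can be chosen almost tangent to $C$, and then $z+Anw$ still lies outside $C$, which is impossible. This argument needs deviations outside $C$ to be sufficiently cheap. If they are not, then long paths stay in thin slabs, and we reach a contradiction by chaining independent slabs together.

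Our method leaves the following questions open.
\begin{op}
For $\tilde p_c<p<1$, the cross-section of $C$ is strictly convex.
\end{op}
\begin{op}
The limit shape of the supercritical contact process in continuous time is differentiable in every dimension.
\end{op}

Section \ref{sec:prelim} sets up a common framework for the two models. The exchange inequality is proven in Section \ref{sec:exchange}, and the two theorems are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}
We write $|x|:=\|x\|_\infty$ and $\Lambda_r:=\{x\in\Z^d:|x|\leq r\}$. A configuration $\omega$ assigns to the vertices i.i.d.\ subsets $\omega_x$ of a set of steps $\mathcal{U}\subset\Lambda_1$. The edge from $x$ to $x+u$ is open if $u\in\omega_x$. We treat two cases, each with a linear time function $t$ and a reference vector $\ee\in\inte C$.
\begin{itemize}
\item \emph{The half-orthant model}, with $\tilde p_c<p<1$. Here $\mathcal{U}=\mathcal{E}_+\cup\mathcal{E}_-$, and $\omega_x$ equals $\mathcal{E}_+$ with probability $p$ and $\mathcal{U}$ otherwise. We take $t(x)=x\cdot\one$ and $\ee=\one$. Under the natural coupling the cluster of $0$ is $\mathcal{C}_0^*$ \cite{HSphase}.
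\item \emph{Supercritical oriented percolation}, with $t(x)=x_d$ and $\ee=e_d$.
\end{itemize}
In both cases $t>0$ on $C\setminus\{0\}$, and $q:=\PP(\omega_0=\mathcal{U})>0$. Let $K\supset C$ be the convex cone generated by $\mathcal{U}$, so that $K=\R^d$ in the first case.

We write $a\to b$ if there is an open path from $a$ to $b$, and add ``in $D$'' if all its vertices can be taken in $D$. Let
\[
\tau(z):=\PP(0\to z),\qquad I(z):=-\log\tau(z).
\]
By the Harris inequality $I$ is subadditive, and $I(z)=O(|z|)$ on $K\cap\Z^d$. The constants $c_0,A_0,A_1,A_2$ depend only on the model. The letter $c$ denotes positive constants that may change from line to line.

We use the inequality of van den Berg and Kesten \cite{BK} in its usual form, and also in the following one. Let $D$ be finite, let $\mathcal{A}$ be a set of sequences $(a_0,\dots,a_{k+1})$, and let $\omega^0,\dots,\omega^k$ be independent configurations. Then
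\begin{multline}\label{eq:bk}
\PP(\text{an open self-avoiding path in $D$ visits some sequence of $\mathcal{A}$ in order})\\
\leq\PP(\text{for some sequence of $\mathcal{A}$ and all $i$, $a_i\to a_{i+1}$ in $D$ in the configuration $\omega^i$}).
\end{multline}
To see this, split the underlying Bernoulli variables into independent copies one at a time. A self-avoiding path uses each variable at most once, so no splitting decreases the probability.

Call a vertex \emph{$m$-out} if it reaches a vertex at distance $m$, and \emph{$m$-in} if it is reached from one. Both events have probability at least some $\theta>0$, for all $m$.

\begin{lem}\label{lem:basic}
Let $\Gamma$ be a closed cone.
\begin{enumerate}
\item[(a)] If $\Gamma\cap C=\{0\}$, then $\tau(z)\leq e^{-c|z|}$ for $z\in\Gamma$.
\item[(b)] If $\Gamma\subset\inte C\cup\{0\}$, then uniformly over $z\in\Gamma$ with $|z|\geq m$,
\[
\PP(0\text{ is $m$-out},\ z\text{ is $m$-in},\ 0\not\to z)=O(e^{-cm}).
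\]
\end{enumerate}
\end{lem}

\begin{proof}
In (a) a constant prefactor is harmless, since $\tau(z)^n\leq\tau(nz)$.

For oriented percolation we use two estimates recorded in \cite[Sec.~2.1]{GGM}; the second is the discrete time form of a result of \cite{GM}. First, the probability that the cluster of $0$ is finite but survives until time $n$ is $O(e^{-cn})$. Second, fix $\varepsilon>0$ and condition on survival. Outside an event of probability $O(e^{-cn})$, the cluster contains no $(x,n)$ with $\mu_p(x)>(1+\varepsilon)n$, and it contains every $(x,n)$ with $\mu_p(x)\leq(1-\varepsilon)n$ that is reached from $\Z^{d-1}\times\{0\}$. These estimates give (a). Applying the first one also backwards in time from $z$ gives (b).

For the half-orthant model we prove (a) by a block argument in the style of \cite{GK}. Given $u\notin C$, choose $g$ with $g\cdot u>0$ and $g\cdot y\leq-2|y|$ on $C$. By compactness it suffices to treat $z$ with $g\cdot z\geq0$. Cut a self-avoiding path from $0$ to $z$ into $N\geq|z|/\ell-1$ pieces whose displacements have norm $\ell$, and a shorter remainder. Call a piece bad if its displacement $y$ has $g\cdot y>-\ell$. At least $cN-1$ pieces are bad, with $c$ independent of $\ell$.

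Let $\delta_\ell$ be the probability that an open bad piece starts in a given cube of side $\ell$. This cube is covered by a bounded number of cubes of side $\varepsilon\ell$, and the lowest corner of each of these reaches all its vertices. For small $\varepsilon$, \eqref{eq:shape} therefore gives $\delta_\ell\to0$. Summing over the sequence of cubes and the set of bad pieces, the BK inequality gives $\tau(z)\leq\sum_{N\geq|z|/\ell-1}(2\cdot3^d)^N\delta_\ell^{cN-1}$. Taking $\ell$ large proves (a).

For (b), let $u\in\inte C$, choose $\varepsilon$ with $u-3\varepsilon\one\in\inte C$, and let $y$ be a lattice point nearest to $\ell(u-3\varepsilon\one)$. The cluster is closed under steps in $\mathcal{E}_+$, so \eqref{eq:shape} gives $\tau(y)\to1$ as $\ell\to\infty$. By \eqref{eq:box} below, which only uses (a), there is $r=O(\ell)$ such that the event $\{0\to y\text{ in }\Lambda_r\}$ fails with probability $\delta_\ell\to0$. Starting from $0$, move from $a$ to $a+y$ if the translate of this event holds, and to $a+3r\one$ otherwise. Since $t(y)>0$, failures occur in disjoint boxes. Hence the probability of $\varepsilon'N$ or more failures in $N$ moves is at most $2^N\delta_\ell^{\varepsilon'N}$. Fix $\varepsilon'$ small and then $\ell$ large. With probability at least $1-e^{-N}$ we end coordinatewise below $N\ell(u-2\varepsilon\one)$, and then all $z$ with $|z-N\ell u|\leq\varepsilon N\ell$ are reached. Compactness gives (b).
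\end{proof}

Fix $A_0\geq1$ with $A_0t(x)>|x|$ on $C\setminus\{0\}$. Lemma \ref{lem:basic}(a), applied to the cone $\{|x|\geq A_0t(x)\}$, gives $c_0>0$ with
\begin{equation}\label{eq:drift}
I(z)\geq c_0\big(|z|-A_0t(z)\big)\quad\text{for all }z\in\Z^d.
\end{equation}
An open self-avoiding path from $0$ to $z$ through $a$ exists with probability at most $\tau(a)\tau(z-a)$. Summing over $a$ and using \eqref{eq:drift}, we find for $r\geq2dA_0|z|$ that
\begin{equation}\label{eq:box}
\PP(0\to z\text{ in }\Lambda_r)\geq\tau(z)-O(e^{-cr}).
\end{equation}

We define the rate function on $K$ by
\[
J(x):=\inf\Big\{\sum_ia_iI(z_i)\::\:x=\sum_ia_iz_i,\ a_i\geq0,\ z_i\in K\cap\Z^d\Big\},
\]
where the sums are finite, and we let $\mathcal{H}:=\{h\in\R^d:\tau(z)\leq e^{-h\cdot z}\text{ for all }z\}$. The function $J$ is finite, subadditive and positively homogeneous, and $J(x)\geq h\cdot x$ for $h\in\mathcal{H}$. On $\inte K$ it is locally Lipschitz, and every subgradient $h\in\partial J(x)$ satisfies $h\in\mathcal{H}$ and $h\cdot x=J(x)$.

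Lemma \ref{lem:basic}(b) and the Harris inequality show that $J=0$ on $\inte C$, and hence on $C\cap\inte K$. In particular, every $h\in\mathcal{H}$ is nonpositive on $C$. If $x\in K\setminus C$, take $g$ with $g\cdot x>0$ that is negative on $C\setminus\{0\}$. By Lemma \ref{lem:basic}(a) a small multiple of $g$ lies in $\mathcal{H}$, so that $J(x)>0$.

The next lemma is a skeleton approximation of the kind developed by Alexander \cite{Al}.

\begin{lem}\label{lem:skeleton}
Uniformly over $x$ in a compact subset of $K\setminus\{0\}$, the following holds for large $L\in\mathbb{N}$. There are a number $\rho\asymp L$ and a random $Z\in\Z^d$ with $|Z|=L$ such that
\[
\EE Z=\rho x,\qquad\EE I(Z)\leq\rho J(x)+O(\log L).
\]
Moreover, with $N=L^{d+2}$, there is $z\in\Z^d$ such that
\begin{equation}\label{eq:approx}
|z/N-x|=O(1/L),\qquad I(z)/N\leq J(x)+O(L^{-1}\log L).
\end{equation}
\end{lem}

\begin{proof}
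Let $z\in K\cap\Z^d$. Cut a self-avoiding path from $0$ to $nz$ into $k$ pieces with displacements $y_i$ of norm $L$, and a shorter remainder. For each $k$ there are at most $|\Lambda_L|^k$ sequences $(y_i)$. By the BK inequality, one of these sequences, for some $k$, satisfies
\[
\sum_iI(y_i)\leq nI(z)+(k+1)\log(2|\Lambda_L|).
\]
Together with \eqref{eq:drift} this gives $k=O(1+n|z|/L)$. Dividing by $n$ and passing to a subsequential limit, we obtain $z=\sum_{|y|=L}a_yy$ with $a_y\geq0$, $\sum a_y=O(|z|/L)$ and $\sum a_yI(y)\leq I(z)+O(|z|L^{-1}\log L)$.

Substitute this in a nearly optimal representation $x=\sum a_iz_i$, for which $\sum a_i|z_i|=O(1)$ by \eqref{eq:drift}. The resulting weights have total mass $1/\rho\asymp1/L$, and normalising them gives the law of $Z$. For \eqref{eq:approx}, take $z=\sum_y\lfloor N\PP(Z=y)/\rho\rfloor y$.
\end{proof}

Finally, we show that long steps into the interior of $C$ may be treated as always open. A \emph{$w$-link} is a step from a vertex $a$ to $a+w$. We write $a\Rightarrow_wb$ if $b$ can be reached from $a$ using open edges and $w$-links.

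\begin{lem}\label{lem:links}
For $u\in\inte C$ there is $c_u>0$ such that, for all nonzero $w\in\R_+u\cap\Z^d$, all $z$ and all $r\geq1$,
\[
\PP(0\Rightarrow_wz\text{ in }\Lambda_r)\leq\theta^{-2}\tau(z)+c_u^{-1}r^{2d}e^{-c_u|w|}.
\]
\end{lem}

\begin{proof}
We may assume that $|w|$ is large. Let $m:=\lceil\varepsilon|w|\rceil$. For small $\varepsilon$, all vectors within distance $4jm$ of $jw$, for some $j\geq1$, have norm at least $m$ and lie in a fixed cone as in Lemma \ref{lem:basic}(b). Outside an event of probability $O(r^{2d}e^{-cm})$, we thus have $a\to b$ whenever $a\in\Lambda_r$ is $m$-out, $b\in\Lambda_r$ is $m$-in, and $b-a$ is such a vector.

Suppose in addition that $0\Rightarrow_wz$ in $\Lambda_r$, that $0$ is $m$-out and that $z$ is $m$-in. The links cut the connection into open paths, possibly trivial. Call such a path long if its endpoints are at distance at least $2m$. A long path contains an $m$-in vertex at distance $m$ from its start and, no earlier, an $m$-out vertex at distance $m$ from its end. The $m$-out vertex of each long path is therefore connected to the $m$-in vertex of the next long path. If the first or last path is not long, we use $0$ or $z$ in the same way. Hence $0\to z$, and the Harris inequality finishes the proof.
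\end{proof}

\section{Proof of the Exchange Inequality}\label{sec:exchange}
We first prove the exchange inequality in a finite form. It is essential that $A_1$ does not depend on $u$.

\begin{prop}\label{prop:finite}
There is $A_1\in\mathbb{N}$ such that for each $u\in\inte C$ there is $D_u$ with the following property. Let $h\in\mathcal{H}$, $z\in\Z^d$, $w\in\R_+u\cap\Z^d$, $n\in\mathbb{N}$ and $R\geq D_u$ satisfy
\begin{gather*}
n\geq\log R,\qquad|w|\geq D_u\log R,\qquad|z|+n|w|\leq R,\\
I(z)\leq n,\qquad h\cdot z\geq0,\qquad|h\cdot w|\geq A_1\Delta,\quad\text{where }\Delta:=1+|h\cdot\ee|\log R.
\end{gather*}
Then $\tau(z+A_1nw)\geq\theta^2/4$.
\end{prop}

In the proof of this proposition, all implied constants depend only on the model.

\subsection{Exploration algorithm}
The algorithm grows several translates of a set, and continues with one whose chance of reaching the target has increased. This selection principle is familiar from rare event simulation, see \cite{AV}. The difficulty here is that all translates must grow in one configuration.

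Fix $M$ with $(1-q/16)^M\leq1/20$, and let $\beta:=80M$ and $\HH:=\{t\leq R^2\}$. The \emph{value} of a finite set $S\subset\HH$ is
\[
\psi(S):=\sum_{k\geq0}\beta^k\,\PP(S\to z-kw\text{ in }\HH).
\]
It is increasing in $S$, and finite if $A_1\geq\log(2\beta)$. By \eqref{eq:box} we have $\psi(\{0\})\geq e^{-n}/2$.

A \emph{stage} takes a set $S$ of positive value and a configuration. For $1\leq j\leq M$ and $s\in\Z$, let $V_j(s)$ be the set of vertices reached from $S+jw$ by an open path in $\HH+jw$ whose vertices, except possibly the last, have time at most $s$. Let
\[
S_j(s):=\big(V_j(s)\cap\{t\geq s-B\}\big)-jw,
\]
where $B$ is fixed below. At $s=\min_St$ all these sets equal $S$, and for large $s$ they are empty. We increase $s$ from $\min_St$ until the first level $\sigma$ at which one of the following rules applies, and use the first rule that does.
\begin{enumerate}
\item[(i)] Some $V_j(\sigma)$ contains a \emph{target} $z+(j-k)w$ with $k\geq0$. The algorithm halts.
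\item[(ii)] Some $j$ has $\psi(S_j(\sigma))\geq4\psi(S)$. The output is $S_j(\sigma)$.
\item[(iii)] All $j$ have $\psi(S_j(\sigma))<\psi(S)/4$. The output is a set $S_j(\sigma-1)$ of value at least $\psi(S)/4$. We call this a \emph{setback}.
\end{enumerate}
In each case we select the smallest admissible $j$. The result depends only on the configuration in $\{t\leq\sigma\}$.

Starting from $S^0:=\{0\}$, we run up to $N:=10n$ stages in independent configurations $\omega^1,\dots,\omega^N$. Stage $\nu$ has input $S^{\nu-1}$, level $\sigma_\nu$, selected index $j_\nu$ and output $S^\nu$. Every $a_\nu\in S^\nu$ has ancestors $a_\mu\in S^\mu$, $\mu<\nu$, and \emph{ancestral paths} $\pi_1,\dots,\pi_\nu$. The path $\pi_\mu$ is open in $\omega^\mu$ and runs from $a_{\mu-1}+j_\mu w$ to $a_\mu+j_\mu w$, and all its vertices except possibly the last have time at most $\sigma_\mu$. If the algorithm halts in stage $\nu$, the same holds with $a_\nu=z-kw$.

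Call a configuration \emph{tame} if $a\in\Lambda_{R^3}$ and $a\to b$ imply
\[
|b-a|\leq A_0t(b-a)+B,
\]
and so in particular $t(b)\geq t(a)-B$. By Lemma \ref{lem:basic}(a) we can fix an integer $B=O(\log R)$ such that $\omega^1,\dots,\omega^N$ are all tame with probability $1-O(1/R)$. In that case, induction gives $|a|\leq A_0t(a)+\nu B$ for $a\in S^\nu$, and all vertices met by the algorithm have norm $O(R^2)$.

\subsection{Bound on the probability of a setback}

\begin{lem}\label{lem:stage}
Given an input $S\subset\Lambda_{O(R^2)}$, the probability that the configuration is tame and the stage ends in a setback is at most $1/10$.
\end{lem}

\begin{proof}
Let $U_i$ be the union over $j>i$ of the clusters of $S+jw$ in $\HH+jw$. It is almost surely finite by \eqref{eq:drift}. Given $U_i$ and the configuration on it, the other vertices are still i.i.d. For $i=M,M-1,\dots,1$ in turn, \emph{trial $i$} explores the cluster of $S+iw$ in $(\HH+iw)\setminus U_i$. A vertex is active if it has been reached but not revealed, and each step reveals an active vertex of minimal time. Let $X_r$ be the conditional expectation of
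\[
\frac1{\psi(S)}\sum_{k\geq0}\beta^k\,\mathbf{1}\big\{S+iw\to z+(i-k)w\text{ in }(\HH+iw)\setminus U_i\big\}
\]
given $U_i$ and the first $r$ steps.

Clearly $X_0\leq1$. If an open path in $\HH+iw$ to $z+(i-k)w$ meets $U_i$, then this vertex is reached from $S+jw$ in $\HH+jw$ for some $j>i$. Its weight in the value of the $j$th translate is $\beta^{k+j-i}$. By translation invariance,
\[
\EE[1-X_0]\leq\sum_{j>i}\beta^{i-j}\leq2/\beta,\qquad\text{so that}\qquad\PP(X_0<1/2)\leq4/\beta.
\]

Stop the trial when it reaches a target or when $X_r\notin[1/4,4)$. This does happen, since $X_r=0$ if the exploration ends without a target. The trial \emph{wins} if it stops with a target or with $X_r\geq4$. The sum above is increasing in the configuration and $\PP(\omega_a=\mathcal{U})=q$, so $X_{r+1}\leq X_r/q$. Optional stopping now shows that the conditional probability of winning is at least $(X_0-1/4)q/4$. The earlier trials are determined by the configuration on $U_i$. Hence the probability that no trial wins is at most
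\[
4M/\beta+(1-q/16)^M\leq1/10.
\]

Suppose now that trial $i$ wins and that the configuration is tame. As long as no target has been reached, any open path to a target ends with a segment of unrevealed vertices that starts in the active set $\mathcal{A}_r$. Therefore
\[
\psi(\mathcal{A}_r-iw)\geq X_r\psi(S).
\]
Let $s^*$ be the largest time of a vertex revealed by the trial, or $\min_St$ if there is none. For $\min_St\leq s<s^*$, consider the moment just before the trial first reveals a vertex of time greater than $s$. Then $\mathcal{A}_r\subset V_i(s)\cap\{t>s\}$ and $X_r\geq1/4$, so (iii) does not apply at level $s$.

If the trial wins by reaching a target, then (i) applies at level $s^*$. Otherwise, note that when a vertex of time $s^*$ was revealed, all active vertices had time at least $s^*$. By tameness the final active set lies in $V_i(s^*)\cap\{t\geq s^*-B\}$, so the condition of (ii) holds at level $s^*$. Thus there is no setback.
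\end{proof}

\subsection{Analysis of the algorithm}
We now glue the stages into a single configuration.

\begin{lem}\label{lem:glue}
Fix $u_1,u_2,\ldots\in\Z^d$. The algorithm can be coupled with a configuration $\omega$ of law $\PP$ such that the following holds for each $\nu$. Suppose that $\omega^1,\dots,\omega^\nu$ are tame, and that the vectors
\[
w_\mu:=(u_\mu+j_\mu w)-(u_{\mu-1}+j_{\mu-1}w),\qquad2\leq\mu\leq\nu,
\]
satisfy $t(w_\mu)\geq2B+2$. Then, for all ancestral paths $\pi_1,\dots,\pi_\nu$, the translates $\pi_\mu+u_\mu$ are open in $\omega$.
\end{lem}

Note that $w_\mu$ is the step from the end of $\pi_{\mu-1}+u_{\mu-1}$ to the start of $\pi_\mu+u_\mu$.

\begin{proof}
Let $\rho_0:=-\infty$ and $\rho_\mu:=\max\{\rho_{\mu-1},\sigma_\mu+t(u_\mu)\}$. Put $\omega_x:=\omega^\mu_{x-u_\mu}$ if $\rho_{\mu-1}<t(x)\leq\rho_\mu$, and sample the vertices above the last slab independently. The $\rho_\mu$ are stopping times. Thus, given everything used up to $\rho_\mu$, the translate of $\omega^\mu$ is i.i.d.\ above $\rho_\mu$, and replacing it there by a translate of $\omega^{\mu+1}$ preserves the law. So $\omega$ has law $\PP$.

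The end of $\pi_1+u_1$ has time at least $\rho_1-B-1$. If the end of $\pi_{\mu-1}+u_{\mu-1}$ has time at least $\rho_{\mu-1}-B-1$, then by tameness $\pi_\mu+u_\mu$ lies in $\{t>\rho_{\mu-1}\}$. All its edges then start in the $\mu$th slab, so it is open in $\omega$. Unless the algorithm halts, its end has time at least $\rho_\mu-B-1$, and the induction continues.
\end{proof}

We use this lemma twice. The first application, with short links, bounds the displacement that selection can produce.

\begin{lem}\label{lem:speed}
With probability $1-O(1/R)$, the algorithm halts or $\max_{a\in S^N}h\cdot a\leq O(n\Delta)$.
\end{lem}

\begin{proof}
Let $Q:=6d+2+\log M$. Choose an integer multiple $\bar w$ of $\ee$ with $|\bar w|=O(\log R)$ and $t(\bar w)\geq2B+2$, such that the error term in Lemma \ref{lem:links}, for $\bar w$ and $r=R^3$, is at most $R^{-Q}$.

Consider a block of $m\leq\lceil\log R\rceil$ consecutive stages, and condition on the earlier stages, which we may assume to be tame. Fix $a,b\in\Lambda_{R^3}$ and indices $i_1,\dots,i_m$. Let $E$ be the event that the block is tame, that it selects these indices, and that its output contains $b$ with ancestor $a$ in its input. Apply Lemma \ref{lem:glue} to the block, with $u_\mu=\mu\bar w-i_\mu w$. On $E$ we obtain $a\Rightarrow_{\bar w}b+m\bar w$ in $a+\Lambda_{R^3}$. By Lemma \ref{lem:links},
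\[
\PP(E)\leq\theta^{-2}e^{-h\cdot(b-a)+m|h\cdot\bar w|}+R^{-Q}.
\]
This is $O(R^{-Q})$ if $h\cdot(b-a)\geq Q\log R+m|h\cdot\bar w|$.

Divide the $N$ stages into $O(n/\log R)$ such blocks. There are $O(R^{Q-1})$ choices of a block, of $a,b$ and of the indices. So with probability $1-O(1/R)$, no block increases the maximum of $h\cdot a$ by more than $Q\log R+m|h\cdot\bar w|=O(\Delta\log R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
By Lemma \ref{lem:stage} and Markov's inequality, with probability at least $3/5-O(1/R)\geq1/2$ all stages are tame, at most $N/4$ of them are setbacks, and the event of Lemma \ref{lem:speed} holds. Suppose that the algorithm does not halt on this event. Then
\[
\psi(S^N)\geq4^{N/2}e^{-n}/2\geq e^{5n}.
\]
On the other hand, $\log|S^N|=O(n)$, $h\cdot z\geq0$ and $h\in\mathcal{H}$. So for a constant $A$ depending only on the model,
\[
\PP(S^N\to z-kw)\leq\min\{1,e^{An\Delta-k|h\cdot w|}\},
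\]
where $S^N$ is regarded as a fixed set. We use $\min\{1,y\}\leq y^s$ with $s:=\log(2\beta)/|h\cdot w|\leq1$. This gives $\psi(S^N)\leq2e^{sAn\Delta}\leq2e^n$ if $A_1\geq A\log(2\beta)$, a contradiction.

So with probability at least $1/2$ the algorithm halts and all stages are tame. Apply Lemma \ref{lem:glue} with $u_\mu=(\mu-1)Mw$. Each $w_\mu$ is a positive integer multiple of $w$, and $t(w)\geq|w|/A_0\geq2B+2$ if $D_u$ is large. We obtain $0\Rightarrow_wz+lw$ for some integer $l\leq MN$. If $A_1\geq10M$, adding links gives $0\Rightarrow_wz+A_1nw$ in $\Lambda_{R^3}$. For large $D_u$, Lemma \ref{lem:links} completes the proof.
\end{proof}

\subsection{Consequences for the rate function}

\begin{prop}[Exchange inequality]\label{prop:exchange}
There is $A_2\geq2$ with the following property. For every rational $u\in\inte C$ and every compact $\mathcal{N}\subset\inte K\cap\{t>0\}$ there is $D$ such that, if $x\in\mathcal{N}$, $0<J(x)\leq1/D$, $h\in\partial J(x)$ and
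\[
\delta:=J(x)\max\Big\{\frac1{|h\cdot u|},\,D\log\frac1{J(x)}\Big\}\leq1,
\]
then $x+A_2\delta u\in C$.
\end{prop}

\begin{proof}
Let $A:=9A_1^2$ and $A_2:=2A$. We first show that, under the same assumptions but for $x$ in the larger compact set $\mathcal{N}+[0,A_2]u$,
\begin{equation}\label{eq:square}
J(x+A\delta u)\leq J(x)^2.
\end{equation}
Let $\varphi:=J(x)$, $L:=\lceil\varphi^{-3}\rceil$ and $N:=L^{d+2}$, and take $z$ from \eqref{eq:approx}. Set $n:=\lceil2N\varphi\rceil$ and $R:=N^2$. Choose $w=ku\in\Z^d$ with $2A_1\delta/\varphi\leq k\leq3A_1\delta/\varphi$.

We check the hypotheses of Proposition \ref{prop:finite} for large $D$. By \eqref{eq:approx} we have $I(z)\leq n$ and $h\cdot z\geq N(\varphi-O(1/L))\geq0$. Also $|z|+n|w|=O(N)$ and $\log R=O(\log(1/\varphi))$. Since $u\in\inte C$ and $h$ is nonpositive on $C$, we have $|h\cdot\ee|=O(|h\cdot u|)$. The definition of $\delta$ therefore gives both $|w|\geq D_u\log R$ and $|h\cdot w|\geq A_1\Delta$.

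We conclude that $J(z+A_1nw)=O(1)$. Now $A_1nk/N\leq A\delta$, and $J$ is locally Lipschitz and nonincreasing in the direction $u$. Hence $J(x+A\delta u)=O(1/L)$, which gives \eqref{eq:square}.

Suppose that $x\in\mathcal{N}$ but $x+A_2\delta u\notin C$. Then $f(s):=-\log J(x+su)$ is finite, Lipschitz and nondecreasing on $[0,2A\delta]$, and $f(A\delta)\geq2f(0)$ by \eqref{eq:square}. Hence there is a point of differentiability $s_1\leq A\delta$ with
\[
f(s_1)\geq\tfrac32f(0),\qquad f'(s_1)\geq\frac{f(0)}{2A\delta}\geq\frac2\delta.
\]
At $x+s_1u$, the first term in the definition of $\delta$ equals $1/f'(s_1)$, and the second has at least halved. So the new value of $\delta$ is at most $\delta/2$. Repeating the argument gives points $s_i\leq2A\delta$ with $f(s_i)\to\infty$, a contradiction.
\end{proof}

\begin{cor}\label{cor:poly}
Let $v\in\partial C\cap\inte K$ with $v\neq0$, and let $g$ be nonpositive on $C$ with $g\cdot\ee=-1$. Then $J(x)\geq c(g\cdot x)^{A_2}$ for all $x$ near $v$ with $g\cdot x>0$.
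\end{cor}

\begin{proof}
Write $x=b-\eta\ee$, where $b\in\partial C$ is near $v$ and $\eta\geq g\cdot x$ is small. Fix a small $y_0$. The function $j(y):=J(b-y\ee)$ is convex, vanishes at $0$ and is positive on $(0,y_0]$. At a point of differentiability with $j(y)\leq y^2$, Proposition \ref{prop:exchange} with $u=\ee$ gives
\[
y\leq A_2\max\big\{j(y)/j'(y),\,Dj(y)\log(1/j(y))\big\}.
\]
The second term is $o(y)$, so $yj'(y)\leq A_2j(y)$. It follows that $y^{-A_2}\min\{j(y),y^2\}$ is nonincreasing on $(0,y_0]$. Its value at $y_0$ is bounded below, uniformly over $b$ near $v$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:op}}\label{sec:main}
Fix $v\in\partial C\cap\inte K$ with $v\neq0$. Both theorems assert that the compact convex set
\[
G:=\{g\in\R^d\::\:g\text{ is nonpositive on }C,\ g\cdot v=0,\ g\cdot\ee=-1\}
\]
has only one element. For small $y>0$ we define
\[
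\lambda(y):=J(v-y\ee)/y,
\]
the cost per unit distance of leaving the cone. This function is positive and nondecreasing. Every $h\in\partial J(v-y\ee)$ satisfies $h\cdot v\leq0$ and $h\cdot(v-y\ee)=y\lambda(y)$. Therefore
\begin{equation}\label{eq:slope}
|h\cdot\ee|\geq\lambda(y),\qquad|h\cdot v|=O(y).
\end{equation}

Let $Z$ be given by Lemma \ref{lem:skeleton} with $x=v$, and let $h\in\mathcal{H}$ satisfy $|h\cdot v|=O(1/L)$. The variables $I(Z)$ and $I(Z)-h\cdot Z$ are nonnegative and have mean $O(\log L)$. So there is $A_3=A_3(v)$ such that, with probability at least $1/2$, $Z$ takes a value $z$ with
\begin{equation}\label{eq:regular}
|z|=L,\qquad I(z)\leq A_3\log L,\qquad|h\cdot z|\leq A_3\log L.
\end{equation}

The first lemma holds whether or not there is a corner at $v$.

\begin{lem}\label{lem:zero}
We have $\lambda(y)\to0$ as $y\downarrow0$.
\end{lem}

\begin{proof}
Suppose that the limit is $\lambda_0>0$. A limit point $h$ of subgradients at $v-y\ee$ satisfies $h\in\mathcal{H}$, $h\cdot v=0$ and $h\cdot\ee=-\lambda_0$. Fix an integer $k>2A_3+1$, and let $D:=d(2k+1)$ and $\varepsilon:=1/(2Dk)$. For small $y$ we have $J(v-y\ee)<(1+\varepsilon)h\cdot(v-y\ee)$. By \eqref{eq:approx} there is $b_0\in\Z^d$ with $h\cdot b_0>0$ and $I(b_0)\leq(1+\varepsilon)h\cdot b_0$. For large $L$, take an integer multiple $b$ of $b_0$ with $D\log L\leq h\cdot b\leq2D\log L$, and take $z$ as in \eqref{eq:regular}.

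Let $r:=\log^2L$, and call $a$ a \emph{source} if $a\to a+b$ in $a+\Lambda_r$. By \eqref{eq:box}, the probability $\pi$ of this event satisfies
\[
\tfrac12L^{-1/k}e^{-h\cdot b}\leq\pi\leq L^{-D}.
\]
Let $W$ be the number of sources in $\Lambda_{2L}$.

Cut a self-avoiding path from $a_0=0$ to $a_{k+1}=z$ where it first reaches $k$ given radii. The BK inequality, summed over the choices of these radii, gives
\[
\sum_{a_1,\dots,a_k\in\Lambda_L}\ \prod_{i=0}^k\tau(a_{i+1}-a_i)\geq\binom Lk\tau(z).
\]
If $a_i+ib\to a_{i+1}+ib$ for $0\leq i\leq k$, and $a_i+(i-1)b$ is a source for $1\leq i\leq k$, then $0\to z+kb$. By the Harris inequality,
\[
\EE[W^k;\,0\to z+kb]\geq\pi^k\binom Lk\tau(z).
\]
If $W>k|\Lambda_{2r}|$, there are $k+1$ sources with disjoint boxes. The left-hand side is therefore at most $(k|\Lambda_{2r}|)^ke^{-h\cdot(z+kb)}+|\Lambda_{2L}|^{2k+1}\pi^{k+1}$. Dividing by $\pi^k$ gives
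\[
\binom LkL^{-A_3}\leq(\log L)^{O(1)}L^{A_3+1}+O(1),
\]
which is false for large $L$.
\end{proof}

\emph{From now on we assume that $G$ has more than one element.} Choose $\xi$ such that $g\cdot\xi$ is not constant on $G$. After scaling $\xi$ and adding a multiple of $\ee$, the range of $g\cdot\xi$ on $G$ is $[-1,1]$. Fix $g_\pm\in G$ with $g_\pm\cdot\xi=\pm1$. The corner provides almost tangent directions that are transversal to any given $h\in\mathcal{H}$.

\begin{lem}\label{lem:corner}
For every $\varepsilon>0$ there are rational $u_+,u_-\in\inte C$ with $g_\pm\cdot u_\pm\geq-\varepsilon$, such that every $h\in\mathcal{H}$ satisfies $|h\cdot u_\pm|\geq|h\cdot\ee|$ for at least one sign.
\end{lem}

\begin{proof}
Every $g\in G$ is negative on the two vectors $\pm\xi+(1+\varepsilon/2)\ee$. By separation, these vectors lie in the open convex cone $\inte C+\R v$. So for large $T$, the vectors $u_\pm:=\pm\xi+(1+\varepsilon/2)\ee+Tv$ lie in $\inte C$. They satisfy $g_\pm\cdot u_\pm>-\varepsilon$ and $u_++u_--2\ee\in\inte C$. These conditions are open, so we may make $u_\pm$ rational. The last one gives $h\cdot u_++h\cdot u_-\leq2h\cdot\ee\leq0$.
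\end{proof}

\begin{lem}\label{lem:log}
For small $y$ we have $\lambda(y)\geq c/\log(1/y)$.
\end{lem}

\begin{proof}
Take $u_\pm$ for $\varepsilon=1/(2A_2)$. Let $x:=v-y\ee$ and $h\in\partial J(x)$, and let $(g,u)$ be the pair whose sign is given by Lemma \ref{lem:corner}. By \eqref{eq:slope} we have $J(x)/|h\cdot u|\leq y$. Proposition \ref{prop:exchange} gives
\[
0\geq g\cdot(x+A_2\delta u)\geq y-\delta/2.
\]
Hence $\delta\geq2y$, which forces $DJ(x)\log(1/J(x))\geq2y$.
\end{proof}

It remains to exclude the slow decay of $\lambda$ that Lemmas \ref{lem:zero} and \ref{lem:log} leave possible. We first find a short connection that leaves the cone at a polynomial cost.

\begin{lem}\label{lem:burst}
Let $g\in\{g_+,g_-\}$, let $y$ be small, and put $L_1:=\lceil y^{-2}\rceil$ and $Y:=\log L_1/(2\lambda(y))$. There is $b_0\in\Lambda_{L_1}$ with $g\cdot b_0\geq Y$ and $\tau(b_0)\geq L_1^{-2d-4}$.
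\end{lem}

\begin{proof}
Suppose not. Let $s:=(d+2)\log L_1/(c_0L_1)\leq1/2$, and define $h'$ by
\[
h'\cdot x:=2\lambda(y)\,g\cdot x-sc_0A_0t(x).
\]
Cut a self-avoiding path each time its displacement $b$ since the previous cut satisfies $|b|=L_1$ or $g\cdot b\geq Y$. Then $g\cdot b\leq Y+O(1)$. Using $\tau(b)^{1/2}\leq\tau(b)^s$ and \eqref{eq:drift}, we get
\[
\tau(b)e^{h'\cdot b}\leq O(L_1)\,\tau(b)^{1/2}e^{-sc_0|b|}=O(L_1^{-d-1}),
\]
since one of the last two factors is at most $L_1^{-d-2}$. The sum over all such $b$ is less than $1/2$. By the BK inequality $\tau(z)e^{h'\cdot z}$ is bounded in $z$, and then $\tau(z)^n\leq\tau(nz)$ gives $h'\in\mathcal{H}$. It follows that
\[
y\lambda(y)\geq h'\cdot(v-y\ee)=2y\lambda(y)-O(s).
\]
So $\lambda(y)=O(y\log(1/y))$, contradicting Lemma \ref{lem:log}.
\end{proof}

We finish by inserting many copies of this connection in a long path, while losing only a constant factor in probability.

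\medskip\noindent\emph{Choice of scales.}
Fix an integer $m\geq8(d+3)A_2$, let $A_4:=A_3+d+3$, and take $u_\pm$ from Lemma \ref{lem:corner} with $\varepsilon:=1/(64m^2A_4)$. Let $y_i:=2^{-m^i}$. Lemma \ref{lem:log} gives $\lambda(y_i)\geq cm^{-i}$, so there are infinitely many $i$ with $\lambda(y_i)\leq2m\lambda(y_{i+1})$. For a large such $i$, set
\[
L:=1/y_{i+1},\quad L_1:=y_i^{-2}=L^{2/m},\quad L_2:=L_1^{2d+6},\quad\ell:=\frac{\log L}{\lambda(1/L)},\quad H:=A_4\log L.
\]
Then $L_2^{A_2}\leq L^{1/2}$. By Lemmas \ref{lem:zero} and \ref{lem:log}, we have $\ell/\log L\to\infty$ and $\ell=O(\log^2L)$.

Let $h\in\partial J(v-\ee/L)$, and let $(g,u)$ be the pair whose sign is given by Lemma \ref{lem:corner}. Lemma \ref{lem:burst} with $y=y_i$ gives $b_0\in\Lambda_{L_1}$ with $g\cdot b_0\geq\ell/(2m^2)$ and $h\cdot b_0\leq I(b_0)\leq\log L$. Choose $w=su\in\Z^d$ with $7A_4\ell\leq s\leq8A_4\ell$, and let $b:=b_0+2w$. By \eqref{eq:slope} and the choice of $\varepsilon$,
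\begin{equation}\label{eq:b}
h\cdot w\leq-7H,\qquad h\cdot b\leq-13H,\qquad g\cdot b\geq\frac{\ell}{4m^2}\geq1,\qquad|b|=O(L_1).
\end{equation}

\noindent\emph{Insertion.}
Let $k:=\lfloor L/L_2\rfloor$. We claim that every $z$ as in \eqref{eq:regular} satisfies
\begin{equation}\label{eq:insert}
\tau(z+kb)\geq\theta^2\tau(z)/8.
\end{equation}

Let $r_z:=2dA_0L$ and $r_{b_0}:=2dA_0L_1$. For $x\in\{z,b_0\}$ define
\[
Q_x:=\{a\in\Lambda_{r_x}\::\:h\cdot x-H\leq h\cdot a\leq H\}.
\]
Every $a\in\Lambda_{r_x}\setminus Q_x$ has $\tau(a)\tau(x-a)\leq e^{-H}$. With \eqref{eq:box} and the choice of $A_4$, this gives $\PP(0\to x\text{ in }Q_x)\geq\tau(x)/2$.

The slabs $\Sigma_j:=\{a:|h\cdot(a-jb)|\leq2H\}$, $0\leq j\leq k$, are disjoint, and $Q_z\subset\Sigma_0$. For $a\in\Sigma_0$ and $1\leq j\leq k$, let $a':=a+(j-1)b+w$, and call $a$ \emph{$j$-marked} if $a'\to a'+b_0$ in $a'+Q_{b_0}$. In that case $a+(j-1)b\Rightarrow_wa+jb$. By \eqref{eq:b}, every $x\in a'+Q_{b_0}$ satisfies
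\[
j\,h\cdot b+4H\leq h\cdot x\leq(j-1)\,h\cdot b-4H.
\]
So the marks depend only on vertices strictly between the slabs.

Consider a fixed self-avoiding path from $0$ to $z$ in $Q_z$. For each $j$, take its first visits to $cL_2/L_1$ radii in $((j-1)L_2,jL_2]$, spaced more than $2r_{b_0}$ apart. These vertices are $j$-marked independently, each with probability at least $L_1^{-2d-4}/2$. So with probability at least $1-ke^{-cL_1}\geq1/2$, the path visits in order vertices $a_1,\dots,a_k$ such that $a_j$ is $j$-marked. In a configuration independent of the marks, there is therefore an open path with this property with probability at least $\tau(z)/4$.

Now condition on the marks and apply \eqref{eq:bk}, with $D=Q_z$, $a_0=0$ and $a_{k+1}=z$. For the independent configurations we take those in the slabs $\Sigma_j$, translated by $-jb$. With probability at least $\tau(z)/4$, there are $j$-marked vertices $a_j$ such that $a_j+jb\to a_{j+1}+jb$ in $Q_z+jb$ for all $0\leq j\leq k$. On this event $0\Rightarrow_wz+kb$ in $\Lambda_{L^2}$. Since $|w|/\log L\to\infty$ and $\tau(z)\geq L^{-A_3}$, Lemma \ref{lem:links} gives \eqref{eq:insert}.

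\medskip\noindent\emph{Conclusion.}
Let $Z':=Z+kb$ if $Z$ satisfies \eqref{eq:regular}, which has probability $\pi\geq1/2$, and let $Z':=Z$ otherwise. By \eqref{eq:insert} we have $\EE I(Z')=O(\log L)$. The point $x:=\EE Z'/\rho=v+\pi kb/\rho$ thus satisfies
\[
J(x)=O(L^{-1}\log L),\qquad|x-v|=O(L_1/L_2),\qquad g\cdot x\geq c/L_2.
\]
Corollary \ref{cor:poly}, on the other hand, gives $J(x)\geq cL_2^{-A_2}\geq cL^{-1/2}$. For large $L$ this is a contradiction, so $G$ has only one element.

For the half-orthant model $K=\R^d$, so this applies to every nonzero $v\in\partial C$. The subdifferential of $\gamma$ at $x\notin\R\one$ is the set $G$ for $v=x+\gamma(x)\one$. A convex function that is differentiable on an open set is continuously differentiable there, which proves Theorem \ref{thm:main}. For oriented percolation, $v=(x,\mu_p(x))$ lies in $\inte K$ precisely when $\mu_p(x)>\|x\|_1$, which proves Theorem \ref{thm:op}.\qed

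\end{document}
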